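\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}
\def\cL{\mathcal L}\def\cZ{\mathcal Z}

\begin{document}

\title{Periodic optimization for almost every quadratic map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for almost every real quadratic map, an open and dense set of H\"older or $C^1$ potentials is maximized by a periodic orbit.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a continuous map of a compact interval $I$ to itself. For a continuous potential $\varphi\colon I\to\mathbb R$ put
\[
\beta(\varphi)=\max_\mu\int\varphi\,d\mu ,
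\]
where $\mu$ ranges over the invariant probability measures. A measure that attains the maximum is called \emph{maximizing}. We take potentials from a Banach space $\cB$, which is either a H\"older space $C^{0,\alpha}(I)$ with $0<\alpha\le1$ or the space $C^1(I)$. In the second case we set $\alpha=1$.

A potential $\varphi\in\cB$ is \emph{locked} if there is a periodic orbit $O$ whose invariant measure $\mu_O$ is the only maximizing measure of every potential near $\varphi$. The locked potentials form an open set $\cL\subset\cB$. If $\cL$ is dense, $f$ is said to have \emph{typical periodic optimization} in $\cB$.

Hunt and Ott \cite{HO} conjectured that optimal orbits are periodic for typical chaotic systems and typical potentials. The formulation in terms of open dense sets goes back to Yuan and Hunt \cite{YH}; see \cite{J2} for a survey. Our main result settles this form of the conjecture for the quadratic family $f_a(x)=ax(1-x)$ on $[0,1]$.

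\begin{theorem}\label{main}
For Lebesgue almost every $a\in(1,4]$, the map $f_a$ has typical periodic optimization in $C^1$ and in $C^{0,\alpha}$ for every $\alpha\in(0,1]$.
\end{theorem}

Contreras \cite{C} proved typical periodic optimization for expanding maps and Lipschitz potentials. Huang, Lian, Ma, Xu and Zhang \cite{HLMXZ} extended it to other uniformly hyperbolic systems and to $C^1$ potentials. Such results account for the \emph{regular} parameters, where $f_a$ has a hyperbolic attracting cycle. The other parameters have positive measure \cite{Ja}, and for almost all of them the critical orbit is dense in a cycle of intervals.

Less is known without uniform hyperbolicity. Li and Zhang \cite{LZ} treat expanding Thurston maps, whose critical orbits are finite. Hao, Huang, Jenkinson and Li \cite{HHJL} treat $\beta$-transformations, and they prove results in which the map is perturbed together with the potential. Huang, Jenkinson, Xu and Zhang \cite{HJXZ} show that on any shift space a typical maximizing measure is periodic or lives on the Markov boundary. When the critical orbit is dense, however, that boundary is the whole space. Generic maximizing measures for nonuniformly hyperbolic flows are studied in \cite{LWW}. To our knowledge, Theorem~\ref{main} was not known for any quadratic map with a dense critical orbit.

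Some parameters must be excluded.

\begin{proposition}\label{feig}
At the Feigenbaum parameter, $f_a$ does not have typical periodic optimization in any of the spaces $C^{0,\alpha}$.
\end{proposition}

We deduce Theorem~\ref{main} from a result about individual maps. From now on $f$ is Lipschitz, and $\cC\supset\partial I$ is a finite set off which $f$ is $C^1$ with nonzero derivative. We call all points of $\cC$ \emph{critical}. Let $\cZ$ be the set of components of $I\setminus\cC$. A word $w=w_0\cdots w_{n-1}$ in the alphabet $\cZ$ has length $|w|=n$ and defines the \emph{cylinder}
\[
[w]=\{x\colon f^i(x)\in w_i\text{ for }0\le i<n\}.
\]
A compact invariant set $K\subset I\setminus\cC$ is \emph{expanding} if $|Df^n|>1$ on $K$ for some $n$. A periodic orbit $O$ is \emph{repelling} if, for some $p\ge1$ and $\lambda>1$, we have $\dist(f^p(x),O)\ge\lambda\dist(x,O)$ near $O$. We call $f$ \emph{admissible} if the following conditions hold.
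\begin{itemize}
\item[(A)] There are $A>0$ and $\theta\in(0,1)$ such that every cylinder $[w]$ has length at most $A\theta^{|w|}$.
\item[(B)] Every periodic orbit is repelling, and every compact invariant subset of $I\setminus\cC$ is expanding.
\end{itemize}
Collet--Eckmann quadratic maps are admissible (see Section~\ref{s:6}), and so are tent maps of slope greater than $1$.

A \emph{critical measure} is a weak accumulation point of $\frac1n\sum_{i<n}\delta_{f^i(c)}$ for some $c\in\cC$. We call it \emph{exceptional} if it is ergodic, is not periodic, has zero entropy, and has a critical point in its support.

\begin{theorem}\label{general}
Let $f$ be admissible. Then every $\varphi$ in a residual subset of $\cB$ is locked or has an exceptional measure as its only maximizing measure. In particular, if $f$ has no exceptional measure, then it has typical periodic optimization in $\cB$.
\end{theorem}

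\begin{corollary}\label{cor}
Typical periodic optimization in $\cB$ holds for every Misiurewicz quadratic map, and for the tent map $x\mapsto s\min(x,1-x)$ for almost every $s\in[\sqrt2,2]$.
\end{corollary}

We do not know whether an exceptional measure of an admissible map can be maximizing on an open set of potentials. Our arguments do not cover $C^r$ potentials with $r>1$, nor measure-theoretic notions of a typical potential.

Our method comes from the work of Burns and Gelfert \cite{BG} on geodesic flows of rank~1 surfaces. They exhaust a nonuniformly hyperbolic system by a sequence of basic sets, using an argument of Anosov to enclose a hyperbolic set of small topological dimension in a locally maximal one. They then pass results from the basic sets to the whole system by taking limits. Here a \emph{basic set} is an expanding set on which $f$ is conjugate to an irreducible one-sided subshift of finite type.

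Limits are not enough for our problem, because periodicity is lost in the limit. We show that the exhaustion reaches the maximum at a finite stage, unless a critical orbit prevents this.

\begin{theorem}\label{exhaust}
An admissible map has a countable family of basic sets with the following property. If $\varphi$ is H\"older and no critical measure is maximizing, then each ergodic maximizing measure is supported on a set of the family.
\end{theorem}

The hypothesis is a zero temperature analogue of the pressure gap of \cite{BCFT}. It depends only on the statistics of the critical orbits, so it is useful even when they are dense. Baire's theorem then reduces the problem to basic sets. This use of a countable family of subsystems is taken from \cite{HJXZ}. Critical measures of positive entropy are ruled out by the next theorem, which Morris \cite{M2} proved for subshifts of finite type.

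\begin{theorem}\label{entropy}
Let $f$ be admissible and $\eta>0$. The set of $\varphi\in\cB$ that have an ergodic maximizing measure of entropy at least $\eta$ is nowhere dense.
\end{theorem}

Section~\ref{s:2} contains preliminaries on cylinders and periodic orbits. Section~\ref{s:3} deals with expanding subsystems. We prove Theorem~\ref{exhaust} in Section~\ref{s:4} and Theorem~\ref{entropy} in Section~\ref{s:5}. The remaining results are proved in Section~\ref{s:6}.

\section{Preliminaries}\label{s:2}

We write $S_n\varphi=\sum_{i<n}\varphi\circ f^i$. The $\alpha$-H\"older constant of $\varphi$ is $[\varphi]_\alpha$, and $\|\varphi\|_\alpha=\|\varphi\|_\infty+[\varphi]_\alpha$. We fix a Lipschitz constant $L\ge2$ for $f$.

\subsection{Cylinders}

In this subsection we assume (A). The nonempty cylinders of words of length $n\geq1$ are disjoint open intervals on which $f^n$ is strictly monotone. Every point outside a countable set has an infinite itinerary, and by (A) the itinerary determines the point. Hence $\cZ$ is a generating partition for every nonatomic invariant measure.

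Given $\varphi$, put $V=1+[\varphi]_\alpha A^\alpha/(1-\theta^\alpha)$. Summing a geometric series gives
\begin{equation}\label{var}
|S_{|w|}\varphi(x)-S_{|w|}\varphi(y)|\le V\theta^{\alpha|w'|}
\qquad\text{for }x,y\in\overline{[ww']} .
\end{equation}
The word $w'$ may be empty.

We next recall the ingredients of Hofbauer's Markov diagram \cite{H}, in the form used by Buzzi \cite{Bu}. For a word with nonempty cylinder, let $F(w)=f^{|w|}([w])$. For the empty word, let $F=I$. For $Z\in\cZ$ we have
\begin{equation}\label{follow}
F(wZ)=f(F(w)\cap Z),\qquad F(Zw)=f^{|w|}(f(Z)\cap[w])\subset F(w).
\end{equation}
A word $w$ is \emph{critical} if $\overline{[w]}$ meets $\cC$. There are at most $2\#\cC$ critical words of each length.

\begin{lemma}\label{critword}
If $[Zw]\ne\emptyset$ and $F(Zw)\neq F(w)$, then $Zw$ is critical.
\end{lemma}

\begin{proof}
This is clear if $w$ is empty. Otherwise \eqref{follow} shows that the open interval $[w]$ meets $f(Z)$ but is not contained in it. So $[w]$ contains an endpoint $f(c)$ of $f(Z)$, where $c\in\cC$ is an endpoint of $Z$. The points of $Z$ close to $c$ belong to $[Zw]$.
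\end{proof}

The \emph{depth} $\ell(w)$ is the length of the shortest suffix $v$ of $w$ with $F(v)=F(w)$. If $\ell(w)\ge1$, this suffix is critical by Lemma~\ref{critword}. From \eqref{follow} we obtain
\begin{equation}\label{depth}
\ell(wZ)\le\ell(w)+1 .
\end{equation}

A nonempty word $w$ is a \emph{loop} at a nonempty interval $D$ if $f^{|w|}(D\cap[w])=D$. A concatenation of loops at $D$ is again a loop at $D$.

\begin{lemma}\label{loop}
If $w$ is a loop, there is a point $z$ with $f^{|w|}(z)=z$ that lies in $\overline{[w^j]}$ for every $j\geq1$.
\end{lemma}

\begin{proof}
The nonempty compact sets $\overline{[w^j]}$ are nested, and by (A) they shrink to a point $z$. Since $f^{|w|}$ maps $\overline{[w^{j+1}]}$ into $\overline{[w^j]}$, it fixes $z$.
\end{proof}

\subsection{Periodic orbits}

Conditions (A) and (B) are not assumed in this subsection or in Section~\ref{s:3}. We call a periodic orbit \emph{hyperbolic} if it is repelling or attracts a neighborhood of itself. The next two lemmas are versions of the locking and smoothing arguments of \cite{YH,HLMXZ}.

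\begin{lemma}\label{near}
Let $O$ be a hyperbolic periodic orbit and let $d=\dist(\cdot,O)$.
\begin{enumerate}
\item There is $C_O$ such that every invariant measure $\nu$ and every $\psi\in C^{0,\alpha}$ satisfy
\[
\Big|\int\psi\,d\nu-\int\psi\,d\mu_O\Big|\le C_O[\psi]_\alpha\int d^\alpha\,d\nu .
\]
\item There is $\rho>0$ such that $\int\min(d,\rho)\,d\nu\le\frac1{10}\int d\,d\nu$ for every invariant measure $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q$ be the period of $O$. Comparing $x$ with a nearest point of $O$ gives
\[
\Big|S_q\psi(x)-q\int\psi\,d\mu_O\Big|\le qL^{q}[\psi]_\alpha\,d(x)^\alpha .
\]
Integrating this proves (1).

If $O$ is attracting, then $\nu\{0<d\le r\}=0$ for a fixed $r>0$, by Poincar\'e recurrence. In this case $\rho=r/10$ works in (2).

Suppose instead that $d(f^p(x))\ge\lambda d(x)$ whenever $d(x)\le r$. For $j\ge0$ let $R_j=\{\lambda^{-j-1}r<d\le\lambda^{-j}r\}$. An orbit of $f^p$ visits $\{d>r\}$ between any two visits to $R_j$. The ergodic theorem therefore gives $\nu(R_j)\le\nu\{d>r\}\le r^{-1}\int d\,d\nu$. Hence
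\[
\int\min(d,\rho)\,d\nu\le\frac1r\Big(\rho+\sum_{j\ge0}\min(\lambda^{-j}r,\rho)\Big)\int d\,d\nu .
\]
The coefficient tends to $0$ with $\rho$.
\end{proof}

\begin{lemma}\label{lock}
Let $K\subset I$ be compact and invariant, and let $O\subset K$ be a hyperbolic periodic orbit. Let $\varphi\in\cB$ and $\|\psi\|_\alpha\le\varepsilon$, where $\varepsilon>0$. Suppose that $\mu_O$ maximizes $\varphi+\psi$ among the invariant measures on $K$. Then there is $\tilde\psi\in\cB$, of norm at most $C\varepsilon$, such that $\mu_O$ is the only maximizing measure on $K$ of every potential $\cB$-close to $\varphi+\tilde\psi$. The constant $C$ depends only on $I$ and $\cB$.
\end{lemma}

\begin{proof}
Put $g=\psi-\varepsilon d^\alpha$. If $\cB=C^{0,\alpha}$, let $\tilde\psi=g$.

If $\cB=C^1$, then $g$ is $2\varepsilon$-Lipschitz. Mollify $g$, and restore its values on $O$ by adding small multiples of fixed bump functions. This yields $3\varepsilon$-Lipschitz functions $\tilde\psi\in C^1$ that agree with $g$ on $O$ and are as uniformly close to $g$ as we wish. We can thus arrange that $|\tilde\psi-g|\le5\varepsilon\min(d,\rho)$, with $\rho$ as in Lemma~\ref{near}(2).

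In both cases every invariant measure $\nu$ on $K$ satisfies
\[
\int(\varphi+\tilde\psi)\,d\mu_O-\int(\varphi+\tilde\psi)\,d\nu\ge\frac\varepsilon2\int d^\alpha\,d\nu .
\]
By Lemma~\ref{near}(1), this inequality survives a small change of the potential if we replace $\varepsilon/2$ by $\varepsilon/4$. Its right side is positive unless $\nu=\mu_O$.
\end{proof}

Taking $K=I$ and $\psi=0$ shows that a potential with a hyperbolic periodic maximizing measure lies in $\overline\cL$.

\section{Uniformly expanding subsystems}\label{s:3}

We begin with Anosov's argument, following \cite[Proposition 4.3]{BG}.

\begin{proposition}\label{anosov}
There is a countable family of basic sets such that every ergodic measure with expanding support is supported on one of them.
\end{proposition}

\begin{proof}
Let $\mu$ be ergodic with expanding support $K$. Choose an adapted metric on $I$, equivalent to the Euclidean one, in which $f$ expands by a factor $\lambda>1$ on a neighborhood $U\subset I\setminus\cC$ of $K$.

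The set $K$ contains no interval, since the iterates of such an interval would grow without bound. So we can cover $K$ by the interiors of finitely many disjoint closed intervals $J_1,\dots,J_r\subset U$ with rational endpoints. For a word $u=u_0\cdots u_{m-1}$ in $\{1,\dots,r\}$, let $J_u$ be the set of $x$ with $f^i(x)\in J_{u_i}$ for all $i<m$. This is a closed interval of length $O(\lambda^{-m})$.

Let $W_m$ be the set of words $u$ of length $m$ for which $J_u$ meets $K$. For large $m$ we claim that
\begin{equation}\label{markov}
f(J_u)=J_{u_1\cdots u_{m-1}}\qquad\text{for all }u\in W_m .
\end{equation}
Indeed, the interval on the right is short and meets $f(K\cap J_{u_0})$, which is a compact subset of the interior of $f(J_{u_0})$. It is therefore contained in $f(J_{u_0})$, and \eqref{markov} follows.

Let $\Sigma$ be the subshift of finite type formed by the sequences all of whose subwords of length $m$ belong to $W_m$. It is irreducible, because the itinerary of a $\mu$-typical point contains each word of $W_m$ infinitely often. By \eqref{markov} and induction, $J_u\ne\emptyset$ for every word $u$ of $\Sigma$. Hence each sequence in $\Sigma$ is the itinerary of exactly one point.

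These points form a compact set $\Lambda$ with $K\subset\Lambda\subset U$. Since the $J_i$ are disjoint, the coding is a conjugacy, and $\Lambda$ is basic. It is determined by the intervals $J_i$ and the finite set $W_m$, so only countably many sets arise.
\end{proof}

We use the following theorem of Contreras \cite[Theorem A]{C}. \emph{Let $T$ be a Lipschitz map of a compact metric space. Suppose that each point has a neighborhood whose preimage is the disjoint union of the images of a bounded number of continuous inverse branches, all contracting by a fixed factor less than $1$. Then the Lipschitz functions that have a periodic maximizing measure are dense among all Lipschitz functions.}

A basic set satisfies these hypotheses with respect to the $\alpha$-th power of an adapted metric. The Lipschitz functions for that metric are the $\alpha$-H\"older functions.

For a basic set $\Lambda$, let $\cA_\Lambda$ be the set of $\varphi\in\cB$ that have a maximizing measure supported on $\Lambda$.

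\begin{proposition}\label{reduce}
The set $\cA_\Lambda\setminus\cL$ is nowhere dense in $\cB$.
\end{proposition}

\begin{proof}
The set $\cA_\Lambda$ is closed and $\cL$ is open. So it suffices to show that each interior point $\varphi$ of $\cA_\Lambda$ lies in $\overline\cL$.

Contreras' theorem gives a function $\psi$ on $\Lambda$, with arbitrarily small $\alpha$-H\"older norm, such that a periodic orbit $O\subset\Lambda$ maximizes $\varphi+\psi$ on $\Lambda$. Extend $\psi$ to $I$ without increasing this norm. By Lemma~\ref{lock}, there is a small $\tilde\psi\in\cB$ such that $\mu_O$ maximizes $\varphi+\tilde\psi$ on $\Lambda$. Since $\varphi+\tilde\psi\in\cA_\Lambda$, the measure $\mu_O$ is maximizing on all of $I$. Hence $\varphi+\tilde\psi\in\overline\cL$, and therefore $\varphi\in\overline\cL$.
\end{proof}

\section{Critical orbits and the exhaustion}\label{s:4}

In this section and the next, $f$ is admissible. For a H\"older potential $\varphi$ we write $\psi=\varphi-\beta(\varphi)$.

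The idea of the following proof is to cut an orbit into loops, long pieces of critical orbits, and a bounded remainder. Loops are controlled by the definition of $\beta(\varphi)$, and pieces of critical orbits by the hypothesis.

\begin{proposition}\label{bounded}
Suppose that $S_k\psi(c)\to-\infty$ for every $c\in\cC$. Then there is $B$ such that $S_n\psi\le B$ on $I$ for all $n$.
\end{proposition}

\begin{proof}
Choose $N$ such that $S_k\psi(c)\le-V$ for all $k>N$ and $c\in\cC$. By \eqref{var},
\begin{equation}\label{critsum}
S_{|v|}\psi\le0\ \text{ on }[v],\quad\text{for every critical word $v$ with }|v|>N .
\end{equation}

By continuity it is enough to consider a point $x$ with an infinite itinerary $w_0w_1\cdots$. Put
\[
D_t=F(w_0\cdots w_{t-1}),\qquad \ell_t=\ell(w_0\cdots w_{t-1}),\qquad S(s,t)=\sum_{s\le i<t}\psi(f^i(x)).
\]
Call the time $t$ \emph{low} if $\ell_t\le N$. Time $0$ is low. At low times, $D_t$ belongs to a finite family of intervals. The cardinality $R$ of this family does not depend on $x$.

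\smallskip
\noindent\textbf{Step 1:} \emph{If $s\le t$, the time $s$ is low, and no time in $(s,t]$ is low, then $S(s,t)\le N\|\psi\|_\infty$.}

Put $t_0=t$, and define $t_{j+1}=t_j-\ell_{t_j}$ for as long as $t_j>s$. The word read between the times $t_{j+1}$ and $t_j$ is critical and has length greater than $N$. So $S(t_{j+1},t_j)\le0$ by \eqref{critsum}. By \eqref{depth}, the function $u\mapsto u-\ell_u$ is nondecreasing. Hence $t_{j+1}\ge s-\ell_s\ge s-N$. The procedure therefore stops at a time $t_*\in[s-N,s]$, and
\[
S(s,t)=S(t_*,t)-S(t_*,s)\le N\|\psi\|_\infty .
\]
In particular, $S(s,t)\le(N+1)\|\psi\|_\infty$ when $s<t$ are consecutive low times.

\smallskip
\noindent\textbf{Step 2:} \emph{If $s\le t$ and $D_s=D_t$, then $S(s,t)\le V$.}

We may assume that $s<t$. By \eqref{follow}, the word $w_s\cdots w_{t-1}$ is a loop at $D_s$. The periodic point $z$ given by Lemma~\ref{loop} satisfies $S_{t-s}\psi(z)\le0$, by the definition of $\beta(\varphi)$. Now apply \eqref{var}.

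\smallskip
\noindent\textbf{Step 3.} Fix $n$ and put $s_1=0$. Given $s_i$, let $s_i'$ be the last low time $t\le n$ with $D_t=D_{s_i}$. Let $s_{i+1}$ be the first low time in $(s_i',n]$, and stop if there is none. The intervals $D_{s_i}$ are distinct, so there are at most $R$ stages. Step 2 bounds each $S(s_i,s_i')$. Step 1 bounds each $S(s_i',s_{i+1})$ and also the final piece, which ends at $n$. Thus
\[
S(0,n)\le R\big(V+(N+1)\|\psi\|_\infty\big).\qedhere
\]
\end{proof}

The next lemma is due to Morris \cite{M1}. We include its short proof.

\begin{lemma}\label{subord}
If $S_n\psi\le B$ for all $n\ge0$, then $S_n\psi\ge-B$ on the support of every maximizing measure.
\end{lemma}

\begin{proof}
The function $u=\sup_{n\ge0}S_n\psi$ takes values in $[0,B]$ and satisfies $u\ge\psi+u\circ f$. If $\mu$ is maximizing, the two sides have the same integral, so they agree $\mu$-almost everywhere. Hence $S_n\psi=u-u\circ f^n\ge-B$ almost everywhere. By continuity, $S_n\psi\ge-B$ on $\supp\mu$.
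\end{proof}

\begin{proof}[Proof of Theorem~\ref{exhaust}]
Take the family given by Proposition~\ref{anosov}, and suppose that no critical measure is maximizing. Then $S_k\psi(c)\to-\infty$ for every $c\in\cC$. For if these sums were bounded below along a subsequence, the corresponding empirical measures would accumulate on a maximizing measure.

Proposition~\ref{bounded} and Lemma~\ref{subord} now show that the support of a maximizing measure contains no critical point. By (B) it is expanding, and Proposition~\ref{anosov} applies.
\end{proof}

\section{Entropy of maximizing measures}\label{s:5}

Bressaud and Quas \cite{BQ} showed that, on a subshift of finite type, periodic orbits approach the maximum faster than any power of their period. We need such an estimate without assuming that $S_n\psi$ is bounded above, since Section~\ref{s:4} does not apply when a critical measure is maximizing. We obtain it by decomposing a maximizing measure into cycles.

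We write $H$ for Shannon entropy and $\mathcal I$ for mutual information. A nonnegative weight $p(y,y')$ on the ordered pairs of a countable set is \emph{balanced} if it has finite total mass and its two marginals agree. A \emph{cycle} of $p$ is a simple directed cycle, possibly with only one vertex, whose edges have positive weight. The following lemma is an entropy version of the counting argument in \cite{BQ}.

\begin{lemma}\label{girth}
Let $p$ be a balanced probability weight whose marginal has finite entropy. If $p$ has no cycle with at most $m$ vertices, then its mutual information is at least $\log(m/e)$.
\end{lemma}

\begin{proof}
Let $Y_1,\dots,Y_m$ be the stationary Markov chain whose consecutive pairs have law $p$. Almost surely the $Y_i$ are distinct. Moreover, the set $\{Y_1,\dots,Y_m\}$ determines their order. Indeed, two different paths through the same $m$ vertices would visit some pair of vertices in opposite orders, and this would produce a cycle within the set.

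Let $\pi$ be an independent, uniformly distributed permutation. The sequence $(Y_{\pi(1)},\dots,Y_{\pi(m)})$ determines both $(Y_1,\dots,Y_m)$ and $\pi$. Each of its terms has the law of $Y_1$. Therefore
\[
mH(Y_1)\ge H(Y_1,\dots,Y_m)+\log m!=mH(Y_1)-(m-1)\,\mathcal I(Y_1;Y_2)+\log m! .
\]
The claim follows from $m!\ge(m/e)^m$.
\end{proof}

\begin{proposition}\label{approx}
Suppose that the $\alpha$-H\"older potential $\varphi$ has an ergodic maximizing measure $\mu$ of positive entropy. Put $\varepsilon_k=V\theta^{\alpha k}$. Then for every $\delta>0$ and all large $k$ there is a periodic orbit $O_k$ with
\[
\#O_k\le e^{2\delta k}\qquad\text{and}\qquad\int\varphi\,d\mu_{O_k}\ge\beta(\varphi)-8\varepsilon_k .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1: a stationary sequence of loops.} This step is Hofbauer's lifting argument \cite{H}. The measure $\mu$ has no atoms, so itineraries define an ergodic process of entropy $h=h(\mu)>0$. Let $\omega=(\omega_i)_{i\in\mathbb Z}$ be its two-sided extension, with law $\mathbb P$ and shift $\sigma$.

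The intervals $F(\omega_{-n}\cdots\omega_{-1})$ decrease with $n$. By Lemma~\ref{critword}, a strict decrease occurs only when $\omega_{-n}\cdots\omega_{-1}$ is critical. By the Shannon--McMillan--Breiman theorem, almost surely this word has probability at most $e^{-hn/2}$ for all large $n$. The critical words of length $n$ with such a small probability have total probability at most $2\#\cC\,e^{-hn/2}$. The Borel--Cantelli lemma shows that the intervals almost surely stabilize.

Their final value $D(\omega)$ takes countably many values, and \eqref{follow} gives $D(\sigma\omega)=f(D(\omega)\cap\omega_0)$. Fix $D$ such that the event $E=\{D(\omega)=D\}$ has positive probability, and condition on $E$. The words $X_1,X_2,\dots$ read between successive visits to $E$ form a stationary sequence of loops at $D$.

By Kac's formula, $|X_1|$ has finite mean $\tau$. The sum of $\psi$ along the orbit segment that reads $X_1$ has mean $\tau\int\psi\,d\mu=0$. Since $\cZ$ is finite and $\tau<\infty$, we also have $H(X_1)<\infty$.

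\smallskip
\noindent\textbf{Step 2: decomposition into cycles.} Put $Y=(X_1,\dots,X_k)$ and $Y'=(X_{k+1},\dots,X_{2k})$. Their joint law $p$ is balanced. Since $\frac1kH(X_1,\dots,X_k)$ has a finite limit,
\begin{equation}\label{info}
\mathcal I(Y;Y')=2H(X_1,\dots,X_k)-H(X_1,\dots,X_{2k})=o(k).
\end{equation}

Let $m=\lfloor e^{\delta k}\rfloor$, and call a cycle \emph{short} if it has at most $m$ vertices. Enumerate the short cycles of $p$. For each in turn, subtract the largest multiple of the indicator of its edge set that leaves the weight nonnegative. In the limit we are left with a balanced weight $p_1$ that has no short cycle.

Now treat the other cycles in the same way. What remains is balanced and has no cycle at all. It vanishes, because a stationary Markov chain on a countable set returns to its initial state. Thus
\[
p=\sum_\gamma a_\gamma\mathbf 1_\gamma,\qquad a_\gamma\ge0,\qquad\sum_\gamma a_\gamma r_\gamma=1,
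\]
where $r_\gamma$ is the number of vertices of the cycle $\gamma$.

Let $t$ be the total mass of $p_1$. View $p$ as a mixture of the normalizations of $p_1$ and $p-p_1$, and let the two-valued variable $\xi$ record the component. If $t>0$, Lemma~\ref{girth} gives
\[
t\log(m/e)\le\mathcal I(Y;Y'\mid\xi)\le\mathcal I(Y;Y')+\log2 .
\]
By \eqref{info}, we have $t\le1/2$ for large $k$. Hence
\begin{equation}\label{short}
\sum_{\gamma\text{ short}}a_\gamma r_\gamma\ge\frac12 .
\end{equation}

\smallskip
\noindent\textbf{Step 3: choosing a cycle.} Identify a vertex $y$ with the concatenation of its $k$ loops, so that $|y|\ge k$. For an edge $(y,y')$, let $g(y,y')$ be the minimum of $S_{|y|}\psi$ on $\overline{[yy']}$. By \eqref{var} and Step 1,
\[
\sum p(y,y')\,g(y,y')\ge-\varepsilon_k .
\]
This sum converges absolutely, because $|Y|$ has finite mean $k\tau$.

The concatenation of the vertices of a cycle $\gamma$ is a loop at $D$. Let $n_\gamma$ be its length, and let $z_\gamma$ be the periodic point given by Lemma~\ref{loop}. Put $b_\gamma=-S_{n_\gamma}\psi(z_\gamma)$. Then $b_\gamma\ge0$ by the definition of $\beta(\varphi)$. On the other hand, $-b_\gamma$ is at least the sum of $g$ over the edges of $\gamma$. Therefore
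\[
\sum_\gamma a_\gamma b_\gamma\le\varepsilon_k\qquad\text{and}\qquad\sum_\gamma a_\gamma n_\gamma=k\tau .
\]

Apply Markov's inequality for the probability weights $a_\gamma r_\gamma$. The cycles with $b_\gamma>8\varepsilon_kr_\gamma$ have weight at most $1/8$, and so do those with $n_\gamma>8k\tau r_\gamma$. By \eqref{short}, some short cycle belongs to neither class. It satisfies $b_\gamma/n_\gamma\le8\varepsilon_k$ and $n_\gamma\le8k\tau m$. For large $k$, the orbit of $z_\gamma$ has the required properties.
\end{proof}

We finish as in \cite{M2}, by penalizing the distance from $O_k$.

\begin{proof}[Proof of Theorem~\ref{entropy}]
Let $\varphi$ belong to the set in question and let $\varepsilon>0$. We will find an open set of potentials that is disjoint from that set and contains a point within $O(\varepsilon)$ of $\varphi$.

Choose $\kappa>0$ with $L^\kappa\theta^{\alpha/2}<1$. Then choose $\delta>0$ and an integer $Q$ such that
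\[
\frac{2\delta}\kappa+\frac{\log2}Q<\eta .
\]
Let $O_k$ be given by Proposition~\ref{approx}. Put $\rho_k=\theta^{\alpha k/2}$, and let $U_k$ be the $\rho_k$-neighborhood of $O_k$. Mollifying $\max(\dist(\cdot,O_k)-\rho_k/4,0)$ at scale $\rho_k/4$ gives a $C^1$ function $\chi_k\ge0$ with
\[
|\chi_k'|\le1,\qquad\chi_k=0\text{ on }O_k,\qquad\chi_k\ge\rho_k/2\text{ off }U_k .
\]
The norms of the $\chi_k$ in $\cB$ are bounded.

Let $\varphi'\in\cB$ satisfy $\|\varphi'-(\varphi-\varepsilon\chi_k)\|_\infty<\varepsilon_k$, and let $\nu$ be an ergodic maximizing measure of $\varphi'$. Comparing $\nu$ with $\mu_{O_k}$ gives $\varepsilon\int\chi_k\,d\nu\le10\varepsilon_k$. Hence
\begin{equation}\label{conc}
\nu(I\setminus U_k)\le20V\rho_k/\varepsilon .
\end{equation}

Put $n=\lfloor\kappa k\rfloor$. The set $U_k$ is a union of $\#O_k$ intervals, and the first $n$ iterates of each have length at most $2\rho_kL^n$. This bound tends to $0$. So for large $k$, each of these iterates meets at most two cylinders of words of length $Q$. Consequently $U_k$ meets at most $e^{2\delta k}2^{n/Q+1}$ cylinders of words of length $n$.

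If $\nu$ has an atom, its entropy is zero. Otherwise $\cZ$ is generating, and conditioning on membership of $U_k$ gives
\[
h(\nu)\le\frac1nH_\nu\Big(\bigvee_{i<n}f^{-i}\cZ\Big)
\le\frac{2\delta k+(n/Q+2)\log2}{n}+\nu(I\setminus U_k)\log\#\cZ .
\]
By \eqref{conc}, the right side is less than $\eta$ for large $k$, independently of $\varphi'$ and $\nu$. The potentials $\varphi'$ form the open set we wanted.
\end{proof}

\section{Typical potentials}\label{s:6}

\subsection{Admissible maps}

\begin{proof}[Proof of Theorem~\ref{general}]
Remove the following sets from $\cB$.
\begin{enumerate}
\item The potentials with more than one maximizing measure. These form a meager set, as they do in any Banach space that is continuously and densely embedded in $C^0(I)$; see \cite[Theorem 3.2]{J1}.
\item The potentials with an ergodic maximizing measure of positive entropy. These form a meager set by Theorem~\ref{entropy}.
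\item The sets $\cA_\Lambda\setminus\cL$, where $\Lambda$ ranges over the countable family of Proposition~\ref{anosov}. Each is nowhere dense by Proposition~\ref{reduce}.
\item The nowhere dense set $\overline\cL\setminus\cL$.
\end{enumerate}
What is left is residual. Let $\varphi$ belong to it, and suppose that $\varphi\notin\cL$.

By (1) and (2), $\varphi$ has a unique maximizing measure $\mu$, which is ergodic and has zero entropy. By (4), Lemma~\ref{lock} and (B), the measure $\mu$ is not periodic. By (3), it is not supported on a basic set of our family. Theorem~\ref{exhaust} therefore shows that $\mu$ is a critical measure. Proposition~\ref{anosov} and (B) show that its support meets $\cC$. Thus $\mu$ is exceptional.

If there is no exceptional measure, then $\cL$ is residual, and hence dense by Baire's theorem.
\end{proof}

\begin{lemma}\label{acip}
An absolutely continuous invariant probability measure $\nu$ of an admissible map has positive entropy.
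\end{lemma}

\begin{proof}
Let $Z_n(x)$ be the cylinder of the first $n$ symbols of the itinerary of $x$. By Lebesgue's differentiation theorem, $\nu(Z_n(x))/|Z_n(x)|$ has a finite limit almost everywhere. Condition (A) and the Shannon--McMillan--Breiman theorem give $h(\nu)\ge-\log\theta$.
\end{proof}

\subsection{The quadratic family}

Here $\cC=\{0,\frac12,1\}$. The map $f_a$ is \emph{Collet--Eckmann} if $|Df_a^n(f_a(\frac12))|$ grows exponentially. We use the following published results.
\begin{itemize}
\item[(Q1)] If $a$ is regular, the basin of the attracting cycle contains $\frac12$, and $f_a$ is uniformly expanding on the complement of the basin \cite[Chapter III]{MS}.
\item[(Q2)] For almost every nonregular $a$, the map $f_a$ is Collet--Eckmann \cite{AM1}, and the orbit of $\frac12$ is equidistributed with respect to an absolutely continuous invariant probability measure \cite{AM2}.
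\item[(Q3)] If $f_a$ is Collet--Eckmann, then all its periodic orbits are hyperbolic repelling, and the lengths of the intervals of monotonicity of $f_a^n$ decay exponentially in $n$ \cite{NS}.
\item[(Q4)] For a $C^2$ interval map, a compact invariant set is expanding if it contains no zero of the derivative and all its periodic points are hyperbolic repelling \cite{Ma}.
\end{itemize}
By (Q3) and (Q4), Collet--Eckmann quadratic maps are admissible.

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose first that $a$ is regular, so that $a<4$. Every point of $(0,1)$ eventually enters a fixed compact forward invariant subinterval of $(0,1)$. By (Q1), an ergodic measure is therefore $\delta_0$, or the measure on the attracting cycle, or has expanding support. Lemma~\ref{lock} and Proposition~\ref{anosov} show that $\cB$ is the union of $\overline\cL$ and countably many sets $\cA_\Lambda$. By Proposition~\ref{reduce} and Baire's theorem, $\cL$ is dense.

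Now let $a$ be a nonregular parameter that satisfies the conclusions of (Q2). Then $f_a$ is admissible and has just two critical measures. One is the periodic measure $\delta_0$. The other is absolutely continuous, so it has positive entropy by Lemma~\ref{acip}. Neither is exceptional, and Theorem~\ref{general} applies. This set of parameters does not depend on $\cB$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For a Misiurewicz map, the point $\frac12$ is not recurrent and all periodic orbits are repelling. Such a map is Collet--Eckmann. Its critical measures other than $\delta_0$ have support disjoint from $\cC$, so none is exceptional.

For almost every slope in $[\sqrt2,2]$, the turning point of the tent map is equidistributed with respect to an absolutely continuous invariant measure \cite{Br}. Lemma~\ref{acip} again excludes exceptional measures. In both cases Theorem~\ref{general} applies.
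\end{proof}

\begin{proof}[Proof of Proposition~\ref{feig}]
We recall the structure of the Feigenbaum map $f$ from \cite[Chapters II and VI]{MS}. Its ergodic measures are $\delta_0$, the measures on periodic orbits $O_n$ of period $2^n$ for $n\ge0$, and a nonatomic measure $\mu_\infty$ on the Cantor set $K=\omega(\frac12)$.

For each $n$, the set $K$ splits into $2^n$ cyclically permuted pieces. Their convex hulls $\Delta_{n,i}\ni f^i(\frac12)$, $1\le i\le2^n$, are disjoint. Each has $\mu_\infty$-measure $2^{-n}$ and contains one point of $O_n$. It also contains two pieces of level $n+1$, which $f^{2^n}$ exchanges.

The real bounds provide a constant $M$ with two properties. The gap between these two pieces has length at least $|\Delta_{n,i}|/M$. And for $1\le i\le j\le2^n$, the diffeomorphism $f^{j-i}\colon\Delta_{n,i}\to\Delta_{n,j}$ has distortion at most $M$. Since $f$ is quadratic, $|f'|\le4|\Delta_{n,1}|/|\Delta_{n,2^n}|$ on $\Delta_{n,2^n}$. The chain rule now gives $|Df^{2^n}|\le4M^2$ on every $\Delta_{n,i}$.

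Let $y\in O_n\cap\Delta_{n,i}$ and $x\in K\cap\Delta_{n,i}$. Then
\[
|\Delta_{n,i}|/M\le|f^{2^n}(x)-x|\le(4M^2+1)\,|x-y| .
\]
The endpoints of $\Delta_{n,i}$ lie in $K$, so $|\Delta_{n,i}|\le M(4M^2+1)\dist(y,K)$. Also $\dist(0,K)>0$. Hence there is $C$ such that every periodic measure $\nu$ and every $\chi\in C^{0,\alpha}$ satisfy
\[
\Big|\int\chi\,d\nu-\int\chi\,d\mu_\infty\Big|\le C[\chi]_\alpha\int\dist(\cdot,K)^\alpha\,d\nu .
\]
If $[\chi]_\alpha<1/C$, it follows that $\mu_\infty$ is the only maximizing measure of $\chi-\dist(\cdot,K)^\alpha$. These potentials form a nonempty open set disjoint from $\cL$.
\end{proof}

\end{document}
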